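\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\eop}{\hfill$\square$}
\newcommand{\sect}[1]{\par\bigskip\centerline{\bf #1}\par}
\begin{document}

\begin{center}
{\large\bf Non-graded simple Lie algebras of polynomial growth\\
beyond the Cartan and Herstein types}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Over any field of characteristic $0$ and for every real $\alpha\ge3$, we
construct continuum many two-generated simple Lie algebras of Gelfand--Kirillov
dimension $\alpha$ whose enveloping algebras have exactly three ideals. None of
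them is a subquotient of an associative algebra of polynomial growth. They are
neither of Cartan type nor of Herstein type, and they have no grading with
finite dimensional components.
\end{abstract}

\sect{\S1. \ Introduction}

Kac [6] and Mathieu [8] classified the simple $\Z$-graded Lie algebras of
polynomial growth over an algebraically closed field of characteristic $0$.
Apart from finite dimensional algebras and loop algebras, they are all Lie
algebras of vector fields. Much less is known without a grading. Call a Lie
algebra {\it non-graded} if it has no grading by an abelian group with finite
dimensional homogeneous components. Xu [16] and Su [15] introduced large
families of non-graded simple Lie algebras, extending those of Cartan and of
Block [3]. Their work raises the question of what a simple Lie algebra of
polynomial growth can look like in general.

To our knowledge, all finitely generated infinite dimensional examples known in
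characteristic $0$ come from two sources. Those of {\it Cartan type} consist of
vector fields or first order differential operators in finitely many variables,
as in [15, 16]. Those of {\it Herstein type} [5] are the quotients of $[Y,Y]$
by its center, where $Y$ is an associative algebra or the space of skew elements
of an associative algebra with involution. Greenfeld [4] realized many growth
functions in this way, using algebras of Nekrashevych [10]. Each known example
of polynomial growth is a subquotient of an associative algebra of polynomial
growth. If this analogue of Ado's theorem held in general, it would bring the
classification within the reach of geometry and associative ring theory. For
linear growth, Mathieu [9] has asked whether vector fields on curves are the
only examples.

We shall show that the analogue of Ado's theorem fails, and that there is a
third kind of simple Lie algebra, beginning at Gelfand--Kirillov dimension $3$.
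In all that follows $\F$ is an arbitrary field of characteristic $0$. If a Lie
algebra $L$ is generated by a finite dimensional subspace $X$, then $X^{(n)}$
is the span of the Lie monomials of length at most $n$ in $X$, and
$\GK L=\limsup_n\log\dim X^{(n)}/\log n$ (see [7]). The enveloping algebra of
$L$ is $U(L)$.

{\bf Main Theorem}. {\it For every real $\alpha\ge3$ there are $2^{\aleph_0}$
pairwise non-isomorphic simple Lie algebras $L$ over $\F$ with the following
properties.

{\rm(1)} $L$ is generated by two elements, $\GK L=\alpha$, and $L$ is
non-graded.

{\rm(2)} The only two-sided ideals of $U(L)$ are $0$, the augmentation ideal
and $U(L)$.

{\rm(3)} $L$ is not a quotient of a Lie subalgebra of any associative algebra of
finite Gelfand--Kirillov dimension. It is not of Herstein type, and it satisfies
no polynomial identity.}

The closest earlier result is due to Penkov and Petukhov [12]. Building on work
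of Zhilinskii, they proved Baranov's conjecture that (2) holds for the
non-diagonal direct limits of finite dimensional simple Lie algebras (see also
[1]). Those algebras are locally finite, so they are never finitely generated.
Biswal and Sierra [2] and Pham and Tan [13] proved that the enveloping algebras
of affine algebras and of the Virasoro algebra become simple at nonzero central
charge. Those Lie algebras have polynomial growth but are not simple.

We borrow two ideas. The first is that of a non-diagonal embedding, in which the
new natural module contains tensor products of old ones. The second is to place
new data so far apart that short words cannot detect them, as in embedding
theorems for groups [11] and in algebras of Toeplitz subshifts [10]. What makes
the two compatible is an abelian ideal of tensors of order at least $3$. Each
tensor supplies a matrix unit of the next algebra, and also survives as a
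tensor for the step after that.

Here is the construction. Fix an integer $d\ge3$. A {\it strip} is a set
$S=\Z\times I$, where $I$ has $w<\infty$ elements, together with an integer
$Q\ge1$. The {\it position} of $s=(n,i)\in S$ is $p(s)=n$. The translation
$\tau(n,i)=(n+Q,i)$ has $N=wQ$ orbits on $S$. Let $E$ and $E^\vee$ be spaces
with dual bases $\{e_s\}$ and $\{e_s^*\}$ indexed by $S$. We let $\tau$ permute
both bases.

The {\it bandwidth} of an $S\times S$ matrix $x$ is the supremum of
$|p(s)-p(u)|$ over all $s,u$ with $x_{su}\ne0$. Let $\cA$ be the algebra of
matrices of finite bandwidth that commute with $\tau$. Choosing the orbit
representatives with positions in $[0,Q)$, we identify
\[
\cA=M_N(\F[\tau^{\pm1}]),\qquad \Lambda:=[\cA,\cA]=\fsl_N(\F[\tau^{\pm1}]).
\tag{1.1}
\]
The Lie algebra $\Lambda$ acts on $E$, and on $E^\vee$ by $x\vf=-\vf\circ x$.
For $v\in E$, $\vf\in E^\vee$ and $s,u\in S$ put
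\[
\pi(v,\vf)=\sum_{k\in\Z}\tau^kv\otimes\tau^k\vf\in\cA,\qquad
\ve_{s,u}=\pi(e_s,e_u^*).
\tag{1.2}
\]
The map $\pi:E\otimes E^\vee\to\cA$ is $\Lambda$-equivariant. The {\it matrix
unit} $\ve_{s,u}$ lies in $\Lambda$ when $s$ and $u$ are in different orbits. To
the strip we attach the Lie algebra
\[
P=\Lambda\ltimes M,\qquad M=M^+\oplus M^-,\qquad
M^+=E^{\otimes d},\quad M^-=(E^\vee)^{\otimes d},
\tag{1.3}
\]
in which $M$ is an abelian ideal.

Given integers $\ell\ge2$ and $q\ge1$, we form a new strip, whose data carry
primes. The finite dimensional $\Lambda$-modules
\[
W=\big(E/(\tau^q-1)E\big)^{\otimes(d-2)},\qquad
W^\vee=\big(E^\vee/(\tau^q-1)E^\vee\big)^{\otimes(d-2)}
\]
are dual to each other, with dual bases indexed by
$K=(S/\langle\tau^q\rangle)^{d-2}$. Set
\[
S'=S\sqcup(S\times K),\qquad p(s,\kappa)=p(s),\qquad Q'=3\ell Q.
\tag{1.4}
\]
Thus $w'=w(1+(qN)^{d-2})$, and we identify
\[
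E'=E\oplus(E^\vee\otimes W^\vee),\qquad E'^{\vee}=E^\vee\oplus(E\otimes W).
\tag{1.5}
\]
Here $\tau'$ acts as $\tau^{3\ell}$ on $E,E^\vee$ and trivially on $W,W^\vee$.
Since $\Lambda$ is perfect, its action on $E'$ gives an embedding
$\rho:\Lambda\to\Lambda'$. This embedding preserves bandwidth. The inclusions
$E\subset E'$ and $E^\vee\subset E'^\vee$ give an embedding $\iota:M\to M'$.
Define $\sigma:M\to\Lambda'$ by
\[
\sigma(a\otimes b\otimes c)=
\begin{cases}
\pi'(\tau^{\ell}a,\ \tau^{\ell}b\otimes\bar c)&\mbox{on }M^+,\\
\pi'(\tau^{-\ell}b\otimes\bar c,\ \tau^{-\ell}a)&\mbox{on }M^-,
\end{cases}
\tag{1.6}
\]
where $c$ stands for the last $d-2$ factors and $\bar c$ is its image in $W$ or
$W^\vee$. Finally, define a linear map $\theta:P\to P'$ by
\[
\theta(x+m)=\rho(x)+\sigma(m)+\iota(m)\quad\mbox{for }x\in\Lambda,\ m\in M.
\tag{1.7}
\]

Start from the strip $S_0$ with $w_0=3d$ and $Q_0=1$. Repeat this step with
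parameters $\ell_j\ge2$ and $q_j\ge1$ for $j=0,1,\dots$, and let
\[
L=L(d;(\ell_j),(q_j))=\varinjlim\,
\big(P_0\stackrel{\theta_0}{\longrightarrow}P_1
\stackrel{\theta_1}{\longrightarrow}P_2\longrightarrow\cdots\big)
\tag{1.8}
\]
be the direct limit of vector spaces. The maps $\theta_j$ are not Lie
homomorphisms. We shall see, however, that the bracket of two given elements,
computed in $P_j$, is independent of $j$ for large $j$. This is the bracket of
$L$.

In Section 2 we prove that every algebra (1.8) is simple and two-generated, and
has properties (2) and (3). In Section 3 we choose the parameters so as to
obtain the rest of the Main Theorem.

\sect{\S2. \ Simplicity and the enveloping algebra}

A {\it basis tensor} is an element $e_{s_1}\otimes\cdots\otimes e_{s_d}$ or
$e^*_{s_1}\otimes\cdots\otimes e^*_{s_d}$ of $M$. By (1.6), $\sigma$ sends these
two tensors to the matrix units
\[
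\ve_{\tau^\ell s_1,\,(\tau^\ell s_2,\kappa)}\quad\mbox{and}\quad
\ve_{(\tau^{-\ell}s_2,\kappa),\,\tau^{-\ell}s_1}
\tag{2.1}
\]
of $\Lambda'$, where $\kappa\in K$ is the class of $(s_3,\dots,s_d)$.
Let $P(n)$ be spanned by the elements of $\Lambda$ of bandwidth at most $n$ and
the basis tensors with $\sum_i|p(s_i)|\le n$. Then
$[P(n),P(n')]\subset P(n+n')$.

{\bf Lemma 2.1}. {\it The map $\theta$ is injective and
$\theta(P(n))\subset P'(n)$. Moreover $\theta[z,z']=[\theta z,\theta z']$ if
$z\in\Lambda$, and also if $z,z'\in P(n)$ with $6n<Q'$.}

{\it Proof}. The maps $\rho$ and $\iota$ are injective, hence so is $\theta$.
The inclusion follows from (2.1). The maps $\sigma$ and $\iota$ are
$\Lambda$-equivariant, which settles the case $z\in\Lambda$. It remains to show
that
\[
[\theta m,\theta m']=[\sigma(m),\sigma(m')]+\sigma(m)\,\iota(m')
-\sigma(m')\,\iota(m)
\]
vanishes for basis tensors $m,m'\in P(n)$.

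Consider the three sets of integers that lie within distance $n$, modulo $Q'$,
of $0$, of $Q'/3$ and of $-Q'/3$. They are disjoint because $6n<Q'$. The indices
of $\iota(m)$ and $\iota(m')$ have positions in the first set. The nonzero rows
and columns of $\sigma(m)$ have positions in the second set if $m\in M^+$, and
in the third if $m\in M^-$. So the last two terms vanish, and so does the first
when $m,m'$ lie in different summands of $M$. When they lie in the same summand,
$\sigma(m)$ and $\sigma(m')$ belong to the same off-diagonal block for (1.5),
and both their products are zero. \eop

We regard each $P_j$ as a subspace of $L$ and write $[\cdot,\cdot]_j$ for its
own bracket. Thus in $L$ we have $x=\rho(x)$ for $x\in\Lambda_j$, and
$m=\sigma(m)+\iota(m)$ for $m\in M_j$. Since $Q_j\to\infty$, Lemma 2.1 shows
that the bracket of $L$ is well defined and that, for $z,z'\in P_j$,
\[
[z,z']=[z,z']_j\quad\mbox{if }z\in\Lambda_j,\mbox{ or if }z,z'\in P_j(n)
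\mbox{ and }6n<Q_{j+1}.
\tag{2.2}
\]
Any finite computation in $L$ therefore takes place in some $P_j$, so $L$ is a
Lie algebra. The construction commutes with extension of the field.

Put $X=P_0(1)$. By (2.2) and induction on the length,
\[
\begin{array}{c}
\mbox{if $6n<Q_{j+1}$, a Lie monomial of length at most $n$ in $X$ has}\\
\mbox{the same value in $L$ as in $P_j$, and this value lies in $P_j(n)$.}
\end{array}
\tag{2.3}
\]

We shall also use the following formula, valid in each $P_j$. Let
$s_1,\dots,s_d$ lie in distinct orbits, and let $u_1,\dots,u_d$ be arbitrary.
As $N\ge3d$, there are $v_1,\dots,v_d$ with positions in $[0,Q)$ whose orbits
are distinct and contain no $s_i$ and no $u_i$. Applying $2d$ matrix units in
succession gives
\[
\ve_{u_1,v_1}\cdots\ve_{u_d,v_d}\,\ve_{v_1,s_1}\cdots\ve_{v_d,s_d}
(e_{s_1}\otimes\cdots\otimes e_{s_d})=e_{u_1}\otimes\cdots\otimes e_{u_d}.
\tag{2.4}
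\]
The same holds in $M^-$ with the transposed units. In particular, a basis tensor
whose indices lie in distinct orbits generates $M^+$ or $M^-$ as a
$\Lambda$-module, and $[\Lambda,P]=P$.

{\bf Lemma 2.2}. {\it Every $z\in P_j$ is the value in $L$ of a Lie polynomial
in $X$ that depends only on $z$ and the parameters $\ell_i,q_i$ with $i<j$. The
algebra $L$ is generated by two elements, and $X$ generates $P_j$ under the
bracket $[\cdot,\cdot]_j$.}

{\it Proof}. Fix distinct $s_1,\dots,s_d\in S_0$ of position $0$. They lie in
distinct orbits in every $S_j$. The space $X$ contains $\fsl_{3d}(\F)\tau^k$ for
$|k|\le1$, and these generate $\Lambda_0$. It also contains the two basis
tensors with indices $s_1,\dots,s_d$. So (2.4) gives the first statement for
$j=0$.

Assume the statement for $j$, and use primes for level $j+1$. Consider the
following elements of $M_j$, where $\ell=\ell_j$:
\[
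y=e_{s_1}\otimes\cdots\otimes e_{s_d},\qquad
y^*=\tau^{-\ell}e^*_{s_1}\otimes\tau^{-\ell}e^*_{s_2}\otimes
e^*_{s_3}\otimes\cdots\otimes e^*_{s_d}.
\tag{2.5}
\]
By (2.1) and invariance under $\tau'=\tau^{3\ell}$, we have
$\sigma(y)=\ve_{a,b}$ and $\sigma(y^*)=\ve_{b,a}$. Here $a=\tau^\ell s_1$ and
$b=(\tau^\ell s_2,\kappa)$ both have position $Q'/3$. The indices of $\iota(y)$
and $\iota(y^*)$ have positions $0$ or $-Q'/3$, so both matrix units kill both
tensors. Further, $y,y^*\in P_{j+1}(2Q'/3)$ and $4Q'<Q_{j+2}$, because
$\ell_{j+1}\ge2$. By (2.2) we may compute in $P_{j+1}$, and we obtain in $L$
\[
h:=[y,y^*]=\ve_{a,a}-\ve_{b,b},\qquad [h,y]=2\sigma(y),\qquad
[h,y^*]=-2\sigma(y^*).
\tag{2.6}
\]

By (2.4), the $\Lambda_j$-modules generated by $\sigma(y)$ and $\sigma(y^*)$ are
$\sigma(M^+)$ and $\sigma(M^-)$. By (2.1), these are the two full off-diagonal
blocks of $\cA'$, and so they generate $\Lambda'$. Next, the tensors
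$\iota(y)=y-\sigma(y)$ and $\iota(y^*)=y^*-\sigma(y^*)$ generate $M'$ as a
$\Lambda'$-module. None of these formulas depends on the later parameters. This
completes the induction.

The space $X$ lies in the subalgebra generated by the following elements of
$P_0$: the Chevalley generators $E_{i,i+1},E_{i+1,i}$ of $\fsl_{3d}(\F)$, the
elements $E_{13}\tau$ and $E_{31}\tau^{-1}$, and the two basis tensors with
indices $s_1,\dots,s_d$. They are eigenvectors with distinct eigenvalues for a
suitable diagonal $h_0\in\fsl_{3d}(\Q)$. Hence their sum and $h_0$ generate $L$.
The last statement follows from the first and (2.3) by taking $\ell_j$ large,
since $P_j$ does not depend on $\ell_j$. \eop

{\bf Theorem 2.3}. {\it For all choices of the parameters, $L$ is simple, and
the augmentation ideal is the only nonzero proper two-sided ideal of $U(L)$.}

{\it Proof}. For $z\in P_j$ write $z=x_j(z)+m_j(z)$ with $x_j(z)\in\Lambda_j$
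and $m_j(z)\in M_j$. Then
\[
x_{j+1}(z)=\rho(x_j(z))+\sigma(m_j(z)),\qquad m_{j+1}(z)=\iota(m_j(z)).
\tag{2.7}
\]
In particular, the $S_j\times S_j$ submatrix of $x_{j+1}(z)$ is $x_j(z)$. Let
$B$ be a finite dimensional subspace of $L$.

{\bf Claim 1}. There are $i,n$ such that $B\subset P_i(n)$ and $x_i$ is
injective on $B$.

Choose $n$, and then $j$ large, so that $B\subset P_j(n)$ and $2n<Q_j$. By
(2.1), $\sigma$ sends distinct basis tensors of $P_j(n)$ to distinct matrix
units. So it is injective on $M_j\cap P_j(n)$. In (2.7), the matrix
$\rho(x_j(z))$ is block diagonal and $\sigma(m_j(z))$ is block off-diagonal.
Thus $x_{j+1}(z)=0$ forces $z=0$, and we take $i=j+1$.

{\bf Claim 2}. For each nonzero $\chi\in B^*$ there are $j$ and a nonzero
$\xi\in\Lambda_j$ of bandwidth less than $Q_j/2$ such that $\xi^2=0$ in $\cA_j$
and
\[
(\ad\xi)^2(z)=-2\chi(z)\,\xi\quad\mbox{for all }z\in B.
\tag{2.8}
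\]

Take $i,n$ from Claim 1. Choose representatives $u_1,\dots,u_{N_i}$ of the
orbits on $S_i$ whose positions exceed $2n$ and differ pairwise by more than
$2n$. Put $v=\sum_ke_{u_k}$. Let $Z$ be the finite set of $s\in S_i$ with
$|p(s)-p(u_k)|\le n$ for some $k$. Then $p(Z)\subset(n,r]$ for some $r$.

For $z\in B$, the vectors $x_i(z)e_{u_k}$ are supported in disjoint parts of
$Z$, one around each $u_k$. If $x_i(z)v=cv$ with $c\in\F$, it follows that
$x_i(z)e_{u_k}=ce_{u_k}$ for all $k$. Then $x_i(z)$ is scalar and traceless, so
$z=0$. Hence $z\mapsto x_i(z)v$ is injective modulo $\F v$, and there is
$\vf\in E_i^\vee$, supported in $Z$, with
\[
\vf(v)=0,\qquad \vf(x_i(z)v)=\chi(z)\quad\mbox{for }z\in B.
\]

Take $j\ge i$ with $Q_j>2r$, and put $\xi=\pi_j(v,\vf)$. It is nonzero and has
bandwidth less than $r$. By (2.7) we still have $\vf(x_j(z)v)=\chi(z)$. The
translates $\tau_j^kZ$ with $k\ne0$ are at distance more than $n$ from $Z$,
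while $x_j(z)$ has bandwidth at most $n$. Therefore
\[
\xi^2=0,\qquad \xi\,x_j(z)\,\xi=\chi(z)\xi .
\]
Being nilpotent, $\xi$ is traceless, so $\xi\in\Lambda_j$. No set $\tau_j^kZ$
contains an index with position in $[-n,n]$, so $\xi$ kills $m_j(z)$. Thus
$(\ad\xi)^2(z)=-2\xi\,x_j(z)\,\xi$, which is (2.8).

{\bf Claim 3}. The element $\xi$ generates $L$ as an ideal, and $\ad\xi$ is not
nilpotent on $L$.

Let $k\ge j$. The image of $\xi$ in $\Lambda_k$ has bandwidth less than $Q_k/2$.
So under (1.1) each of its nonzero entries is a monomial in $\tau_k$, hence a
unit. For a commutative unital $\F$-algebra $R$, the ideals of $\fsl_N(R)$ are
the spaces $\fsl_N(\F)\otimes\mathfrak a$, with $\mathfrak a$ an ideal of $R$.
Thus the ideal of $L$ generated by $\xi$ contains $\Lambda_k$, and therefore
$[\Lambda_k,P_k]=P_k$, for all $k\ge j$.

Call the largest $a$ with $T^a\ne0$ the {\it height} of a nilpotent operator
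$T$. In characteristic $0$, the height of $T\otimes1+1\otimes T'$ is the sum of
the heights of $T$ and $T'$. Suppose $\xi$ is nilpotent on $E_k$, of height
$a_k$. This holds for $k=j$, with $a_j=1$. Since $\xi$ has a unit entry, it acts
nontrivially on $E_k^\vee/(\tau_k^{q_k}-1)E_k^\vee$. So it has positive height
on $W_k^\vee$. By (1.5), $\xi$ is nilpotent on $E_{k+1}$ and $a_{k+1}>a_k$.

For $a=a_k$ and $x\in\cA_k$ we have
\[
(\ad\xi)^{2a}(x)=(-1)^a\binom{2a}{a}\,\xi^a x\,\xi^a .
\]
This is nonzero for some $x$, because $\cA_k$ is a prime ring. We may take
$x\in\Lambda_k$, since $\cA_k$ is the sum of $\Lambda_k$ and its center. As
$a_k\to\infty$, the claim follows.

Now let $0\ne z\in L$ and apply Claim 2 to $B=\F z$. The ideal generated by $z$
contains $\xi$, so it equals $L$ by Claim 3. Thus $L$ is simple.

Finally, let $J$ be a nonzero proper ideal of $U(L)$. Take $0\ne u\in J$, of
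degree $t\ge1$ in the Poincar\'e--Birkhoff--Witt filtration. Choose $B$ so that
$u$ is a combination of products of at most $t$ elements of $B$. The symbol
$f\in S^t(B)$ of $u$ is a nonzero polynomial function on $B^*$. Choose $\chi$
with $f(\chi)\ne0$, and let $\xi$ be given by Claim 2.

The derivation $D=\ad\xi$ of $U(L)$ satisfies $D^3(B)=0$. So $D^{2t}$ kills all
products of fewer than $t$ elements of $B$, and the Leibniz rule with (2.8)
gives
\[
D^{2t}(u)=(-1)^t(2t)!\,f(\chi)\,\xi^t\quad\mbox{in }U(L).
\tag{2.9}
\]
Hence $\xi^t\in J$, and $(\ad\xi)^{2t-1}(L)\subset J\cap L$. By Claim 3,
$J\cap L\ne0$. Since $L$ is simple, $L\subset J$, and $J$ is the augmentation
ideal. \eop

{\bf Corollary 2.4}. {\it {\rm(i)} Every $L$-module with nonzero action is a
faithful $U(L)$-module.

{\rm(ii)} If a Lie subalgebra of an associative algebra $A$ maps onto $L$, then
some finitely generated subalgebra of $A$ has infinite Gelfand--Kirillov
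dimension.

{\rm(iii)} Let $Y$ be any associative algebra, or the space of skew elements of
any associative algebra with involution. Then $L$ is not a quotient of $[Y,Y]$
by a central ideal.

{\rm(iv)} $L$ satisfies no nontrivial Lie polynomial identity.}

{\it Proof}. (i) is immediate from Theorem 2.3.

(ii) We may assume that the Lie subalgebra $H$ is finitely generated, and that
$A$ is unital and generated by $H$. The subalgebra of $A\otimes A^{\rm op}$
generated by the elements $h\otimes1-1\otimes h$, $h\in H$, acts on $H$ and on
its quotient $L$. By (i), its image in ${\rm End}(L)$ is isomorphic to $U(L)$.
Thus $\GK U(L)\le2\GK A$. But $U(L)$ contains $U(\fsl_N(\F))$, of
Gelfand--Kirillov dimension $N^2-1$, for arbitrarily large $N$.

(iii) Suppose $L$ is such a quotient. Take $h,e\in L$ with $[h,e]=2e\ne0$, and
lift them to $\tilde h,\tilde e\in[Y,Y]$. After adding a central element to
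$\tilde e$, we have $[\tilde h,\tilde e]=2\tilde e$. For $k=1,3,5$ the
associative power $\tilde e^k$ lies in $Y$. It lies in $[Y,Y]$ because
$[\tilde h,\tilde e^k]=2k\tilde e^k$. Let $e_k$ be its image in $L$.

Write $\ad\tilde e^k=\lambda^k-\mu^k$, where $\lambda,\mu$ are left and right
multiplication by $\tilde e$. With $x=\lambda-\mu$ we have
\[
\lambda^3-\mu^3=x^3+3\lambda\mu x,\qquad
\lambda^5-\mu^5=x^5+5\lambda\mu x^3+5(\lambda\mu)^2x .
\]
Eliminating $\lambda\mu$ shows that the element
\[
e_1^6-5e_1^3e_3-5e_3^2+9e_1e_5\in U(L)
\tag{2.10}
\]
acts as zero on $L$. It is nonzero, since its symbol is $e^6$. This contradicts
(i).

(iv) A nonzero Lie polynomial is nonzero in the free associative algebra, so it
does not vanish on $\mathfrak{gl}_n(\F)$ for large $n$. All these algebras embed
in $L$. \eop

{\bf Example 2.5}. Take $d=3$ and all $q_j=1$. Then
\[
P_0=\fsl_9(\F[\tau^{\pm1}])\ltimes\big(E^{\otimes3}\oplus(E^\vee)^{\otimes3}\big),
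\qquad E=\F[\tau^{\pm1}]^9 .
\]
The constant matrices in the algebras $\Lambda_j$ form a chain
$\fsl_9(\F)\subset\fsl_{270\ell_0}(\F)\subset\cdots$ in $L$. If $V$ is the
natural module of $\fsl_{N_j}(\F)$, then the natural module of the next term
restricts to $3\ell_j$ copies of $V\oplus(V^*\otimes V^*)$. So the two-generated
algebra $L$ contains a non-diagonal limit of the kind studied in [12].

\sect{\S3. \ Growth, gradings and isomorphism classes}

In this section we fix a real number $\alpha\ge3$ and put
\[
d=\lfloor\alpha\rfloor,\qquad \beta=\frac{\alpha-d}{d(d-2)},\qquad
q_j=\lceil\ell_j^{\,\beta}\rceil .
\tag{3.1}
\]
Then $0\le\beta<1$ and $q_j\le\ell_j$, and $L$ depends only on the sequence
$(\ell_j)$. For $\alpha=3$ these are the algebras of Example 2.5.

{\bf Theorem 3.1}. {\it There are functions $f_0,f_1,\dots$, depending only on
$\alpha$, with the following property. If
$\ell_j\ge f_j(\ell_0,\dots,\ell_{j-1})$ for all $j$, then $\GK L=\alpha$ and
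$L$ is non-graded. The algebras given by such sequences fall into
$2^{\aleph_0}$ isomorphism classes.}

{\it Proof}. We shall impose finitely many lower bounds on each $\ell_j$, in
terms of the earlier terms, and let $f_j$ be their maximum. The symbol $C_j$
denotes constants that depend only on $\alpha$ and $\ell_0,\dots,\ell_{j-1}$.

{\bf Claim 1}. If $Q_{j+1}\le6n<Q_{j+2}$, then $\dim X^{(n)}\le C_jn^\alpha$.

By (2.3), $X^{(n)}\subset P_{j+1}(n)$. Counting matrix entries and basis
tensors, with $w=w_{j+1}$, gives
\[
\dim X^{(n)}\le Q_{j+1}w^2(2n+1)+2\big(w(2n+1)\big)^d\le3^{d+1}(wn)^d .
\tag{3.2}
\]
By (1.4) and (3.1), $w^d\le C_j\ell_j^{\,\alpha-d}$. Also $\ell_j\le2n$, since
$3\ell_j\le Q_{j+1}\le6n$. This proves the claim.

{\bf Claim 2}. There is an integer $C_j$ such that
$\dim X^{(C_j\ell_j)}\ge\ell_j^{\,\alpha}$.

Drop the index $j$ from the data of the strip, and use primes for level $j+1$.
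Call a family of elements {\it short} if it lies in $X^{(C_j\ell)}$ for some
$C_j$. By Lemma 2.2, $X^{(C_j)}$ contains $\fsl_N(\F)\tau^k$ for $|k|\le1$ and
the two basis tensors of $M$ with indices $s_1,\dots,s_d$. As $\fsl_N(\F)$ is
perfect, it follows that the elements of $\Lambda$ of bandwidth at most $n$ lie
in $X^{(C_j(n+1))}$.

Let $\Theta$ be the set of basis tensors of $M$ with all positions in
$[-2Q',2Q']$. By (2.4), $\Theta$ is short. It contains the tensors $y,y^*$ of
(2.5). So by (2.6), $\sigma(y^*)$ and $\iota(y)=y-\sigma(y)$ are short. Now
apply (2.4) to $y^*$ and use the equivariance of $\sigma$. This shows that
$\sigma(\Theta\cap M^-)$ is short.

Since $q\le\ell$, every $\kappa\in K$ is represented by indices with positions
in $[0,Q')$. Hence by (2.1), $\sigma(\Theta\cap M^-)$ contains $\ve_{b,s_i}$ for
$1\le i\le d$ and all $b\in S\times K$ with $0\le p(b)<Q'$. There are at least
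$\ell q^{d-2}$ such $b$. The elements
\[
\ve_{b_1,s_1}\cdots\ve_{b_d,s_d}\,\iota(y)
=e_{b_1}\otimes\cdots\otimes e_{b_d}\in M'
\tag{3.3}
\]
are therefore short and linearly independent. Their number is at least
$(\ell q^{d-2})^d\ge\ell^\alpha$. This proves the claim.

We require $\log\ell_j$ to exceed the constants in Claims 1 and 2. Then
$\dim X^{(n)}\le n^\alpha\log(2n)$ for all large $n$, and
$\dim X^{(n)}\ge\ell_j^{\,\alpha}$ for some $n\le\ell_j\log\ell_j$. Since we may
also require $\ell_j\ge j$, we obtain $\GK L=\alpha$.

We turn to gradings. Let $\Omega$ be the algebraic closure of
$\Q(t_1,t_2,\dots)$. It is countable, and every finitely generated subfield of
$\F$ embeds in it.

{\bf Claim 3}. Let $P$ be an algebra (1.3) over $\Omega$. In any $\Z^r$-grading
of $P$, the component of degree $0$ has dimension at least $\lfloor N/2\rfloor$.

The grading gives an action of the group $T=(\Omega^\times)^r$ on $P$. The ideal
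$M$ is the largest solvable ideal, so it is $T$-stable and hence graded. Thus
$\Lambda=P/M$ has a grading $\bigoplus_\gamma\Lambda^\gamma$, and it suffices
to bound $\dim\Lambda^0$.

The group $T$ acts by automorphisms on the centroid $\Omega[\tau^{\pm1}]$ of
$\Lambda$. Each automorphism has the form $\tau\mapsto c\tau^{\pm1}$, and the
sign is $+$ because $T$ is divisible. So multiplication by $\tau$ is homogeneous
of some degree $\nu\in\Z^r$. Hence
$\fsl_N(\Omega)=\Lambda/(\tau-1)\Lambda$ is graded by $\Z^r/\Z\nu$. Its zero
component is the image of $\Lambda^0$, since $\Lambda^{k\nu}=\tau^k\Lambda^0$.

The group $\Z^r/\Z\nu$ has cyclic torsion, so it embeds in $\Omega^\times$. The
zero component is therefore the fixed algebra of a semisimple automorphism of
$\fsl_N(\Omega)$. Such an automorphism stabilizes a Borel subalgebra and a
Cartan subalgebra contained in it [14, Theorem 7.5]. It thus permutes the $N-1$
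simple coroots by a diagram automorphism, with at least $\lfloor N/2\rfloor$
orbits. The orbit sums are fixed and linearly independent. This proves the
claim.

{\bf Claim 4}. The lower bounds can be chosen so that $L$ is non-graded over
every $\F$.

Fix a basis of $X$ defined over $\Q$, and let $\cF$ be the free Lie algebra over
$\Omega$ on this basis. By Lemma 2.2, $\cF$ maps onto $L$ and onto each $P_j$,
taken over $\Omega$. A {\it test} is a finite generating family $b_k$ of $\cF$
together with degrees $\gamma_k\in\Z^r$, for some $r\ge0$. There are countably
many tests, and we enumerate them.

Given a test and a quotient $H$ of $\cF$, let $H^\gamma$ be spanned by the
values of the Lie monomials in the $b_k$ of total degree $\gamma$. Say that $H$
{\it passes the test at level} $n$ if
\[
\mbox{the sum }\textstyle\sum_\gamma H^\gamma\mbox{ is not direct, or }
\dim H^0\ge n.
\tag{3.4}
\]
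By Claim 3, $P_j$ passes every test at level $\lfloor N_j/2\rfloor$. Each
alternative in (3.4) is certified by the values of finitely many elements of
$\cF$. By (2.3), these values are the same in $L$ once $\ell_j$ is large. We
require this for the first $j$ tests. Since $N_j\to\infty$, the algebra $L$ over
$\Omega$ then passes every test at every level.

Suppose that $L$ over $\F$ is graded by an abelian group, with finite
dimensional components. As $L$ is finitely generated, we may assume that the
group is finitely generated. Dividing by its finite torsion subgroup, we may
assume that it is $\Z^r$. Decompose each basis vector of $X$ into homogeneous
components. Lift these components to Lie polynomials $b_k$ over $\F$, in such a
way that the lifts add up to the corresponding free generator.

The coefficients of the $b_k$ lie in a finitely generated subfield, which we
embed in $\Omega$. The $b_k$ with their degrees then form a test. Condition
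(3.4) is unchanged by field extension. So $L$ over $\Omega$ fails this test at
some level, a contradiction. This proves the claim.

It remains to count the isomorphism classes. Fix $\ell_0,\dots,\ell_{j-1}$ and
an allowed value $\ell$ of $\ell_j$. Define $y,y^*\in M_j$ by (2.5) with this
number $\ell$. By Lemma 2.2 they are the values of two elements of $\cF$ that do
not depend on the actual choice of $\ell_j,\ell_{j+1},\dots$. If $\ell_j=\ell$,
then $[y,y^*]\ne0$ in $L$ by (2.6). If $\ell_j$ is sufficiently large, then
$[y,y^*]=0$ by (2.2). Making one of these two choices for each $j$ gives
$2^{\aleph_0}$ allowed sequences for which the kernels of $\cF\to L$ are
pairwise distinct.

An isomorphism over $\F$ between two of these algebras is defined over a
finitely generated subfield, so it yields an isomorphism over $\Omega$. A
countable Lie algebra receives only countably many homomorphisms from $\cF$.
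Hence each isomorphism class contains only countably many of our sequences.
\eop

The Main Theorem now follows from Lemma 2.2, Theorem 2.3, Corollary 2.4 and
Theorem 3.1.

By Corollary 2.4(ii), $L$ is not even a subquotient of the Lie algebra of
differential operators on a smooth affine variety. Nor is it a subquotient of
one of the algebras in [15]. Indeed, those act faithfully by differential
operators with exponential-polynomial coefficients, and finitely many such
operators generate an associative algebra of polynomial growth.

The construction has two limitations. It needs three tensor factors, so it gives
nothing in Gelfand--Kirillov dimension below $3$. Also $L$ is not finitely
presented. By (2.3), any finite set of its relations holds in some $P_j$, and
$P_j$ is not a quotient of the simple algebra $L$. This leaves the following
questions.

{\bf Problem 3.2}. Let $\mathfrak g$ be a finitely generated simple Lie algebra
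of polynomial growth in characteristic $0$. Must $\mathfrak g$ be a subquotient
of an associative algebra of polynomial growth if $\GK\mathfrak g<3$? Must it be
one if $\mathfrak g$ is finitely presented?

\sect{References}
\small
\begin{list}{}{\leftmargin=2.4em\labelwidth=2em\itemsep=0pt}
\item[{[1]}] Yu.~Bahturin, H.~Strade, ``Some examples of locally finite simple
Lie algebras,'' {\it Arch.~Math.}, {\bf65} (1995), 23--26.
\item[{[2]}] R.~Biswal, S.~J.~Sierra, ``Ideals in enveloping algebras of affine
Kac--Moody algebras,'' arXiv:2112.08334.
\item[{[3]}] R.~Block, ``On torsion-free abelian groups and Lie algebras,''
{\it Proc.~Amer.~Math.~Soc.}, {\bf9} (1958), 613--620.
\item[{[4]}] B.~Greenfeld, ``Growth of finitely generated simple Lie algebras,''
arXiv:2006.14504.
\item[{[5]}] I.~N.~Herstein, {\it Topics in Ring Theory}, University of Chicago
Press, 1969.
\item[{[6]}] V.~G.~Kac, ``Simple irreducible graded Lie algebras of finite
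growth,'' {\it Math.~USSR-Izv.}, {\bf2} (1968), 1271--1311.
\item[{[7]}] G.~R.~Krause, T.~H.~Lenagan, {\it Growth of Algebras and
Gelfand--Kirillov Dimension}, revised edition, Amer.~Math.~Soc., 2000.
\item[{[8]}] O.~Mathieu, ``Classification of simple graded Lie algebras of
finite growth,'' {\it Invent.~Math.}, {\bf108} (1992), 455--519.
\item[{[9]}] O.~Mathieu, ``On simple Lie algebras of GK-dimension one,''
arXiv:2612.48864.
\item[{[10]}] V.~Nekrashevych, ``Growth of \'etale groupoids and simple
algebras,'' {\it Internat.~J.~Algebra Comput.}, {\bf26} (2016), 375--397.
\item[{[11]}] B.~H.~Neumann, H.~Neumann, ``Embedding theorems for groups,''
{\it J.~London Math.~Soc.}, {\bf34} (1959), 465--479.
\item[{[12]}] I.~Penkov, A.~Petukhov, ``On ideals in the enveloping algebra of a
locally simple Lie algebra,'' arXiv:1210.0466.
\item[{[13]}] T.~A.~Pham, H.~Tan, ``Nonzero central quotients of the Virasoro
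enveloping algebra are simple,'' arXiv:2611.33310.
\item[{[14]}] R.~Steinberg, ``Endomorphisms of linear algebraic groups,''
{\it Mem.~Amer.~Math.~Soc.}, {\bf80} (1968).
\item[{[15]}] Y.~Su, ``Structure of a new class of non-graded infinite
dimensional simple Lie algebras,'' {\it J.~Algebra}, {\bf267} (2003), 542--558.
\item[{[16]}] X.~Xu, ``Nongraded infinite-dimensional simple Lie algebras,''
arXiv:math/0011264.
\end{list}
\end{document}
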